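\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\osc}{\operatorname{osc}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Blocks, tubes and the dimension of the boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the boundary of the deformation space of a hyperbolic 3-manifold with incompressible boundary has Hausdorff dimension smaller than that of the ambient character variety, by an amount depending only on the dimension of that variety. The same holds for the Bers boundary of Teichm\"uller space, where we also bound the Minkowski dimension. The proof rests on an exponential growth estimate for infinitesimal deformations in a degenerate end, which requires no bound on the injectivity radius.
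\end{abstract}

\maketitle

\section{Introduction}

The interior of the deformation space of a hyperbolic 3-manifold is described by Teichm\"uller theory, but its boundary is much wilder. Components of the interior can bump there \cite{AC}, and local connectivity can fail \cite{Br,Mag}. Understanding this boundary was one of the aims of Brock, Bromberg, Canary and Minsky \cite{BBCM}, who used model manifolds to turn the internal geometry of a 3-manifold into control of its deformations. In this paper we use model manifolds to bound the size of the boundary.

Let $M$ be a compact, orientable, hyperbolizable 3-manifold with incompressible boundary, and let $AH(M)$ be the space of conjugacy classes of discrete, faithful representations of $\pi_1(M)$ in $\mathrm{PSL}_2(\C)$. Let $d\ge1$ be the complex dimension of the Teichm\"uller space of the non-toroidal part of $\partial M$. Then $AH(M)$ is a closed subset of a character variety of real dimension $2d$. The basic fact about its boundary is the following solution of a conjecture of Bers, Sullivan and Thurston.

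\medskip\noindent
{\bf Density Theorem} \cite{BCM}{\bf:} {\em $AH(M)$ is the closure of its interior.}
\medskip

This places no restriction on the dimension of the boundary, and the nearest analogies suggest that the dimension might be full. The boundary of the Mandelbrot set has Hausdorff dimension two (Shishikura \cite{Sh}), as does the limit set of any finitely generated, geometrically infinite Kleinian group (Bishop--Jones \cite{BJ}). Our main theorem says that deformation spaces of Kleinian groups behave in the opposite way.

\begin{theorem}\label{main}
For each $d\ge1$ there exists $\epsilon(d)>0$ such that, for every $M$ as above,
$$\dim_H\partial AH(M)\le\dim_P\partial AH(M)\le 2d-\epsilon(d).$$
\end{theorem}

Here $\dim_H$ and $\dim_P$ denote Hausdorff and packing dimension. The bound applies in particular to the set of all geometrically infinite representations. Since the boundary separates, its dimension is at least $2d-1$. In Section \ref{proof} we prove the pared version of the theorem, which includes quasifuchsian spaces of punctured surfaces and the Maskit slice.

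The oldest example of such a boundary is that of Bers \cite{Be}. A closed Riemann surface $Y$ of genus $g\ge2$ determines an embedding of Teichm\"uller space as a bounded domain $\mathcal B_Y\subset\C^d$, where $d=3g-3$.

\begin{theorem}\label{bers}
For every $Y$ we have $\dim_P\partial\mathcal B_Y\le 2d-\epsilon(d)$. Moreover, the upper Minkowski dimension of $\partial\mathcal B_Y$ is less than $2d$: there are $C_Y,\epsilon_Y>0$ such that, for $r<1$, its $r$-neighborhood has volume at most $C_Yr^{\epsilon_Y}$.
\end{theorem}

When $M$ is acylindrical, Thurston's Bounded Image Theorem (see \cite{BBCM}) provides another bounded domain, the image of the skinning map $\sigma_M$.

\begin{corollary}\label{skin}
If $M$ is acylindrical and has no torus boundary components, then the frontier of the image of $\sigma_M$ has packing dimension at most $2d-\epsilon(d)$.
\end{corollary}

\subsubsection*{Growth of deformations}
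The model of a degenerate end is a stack of standard blocks $B_k$ and tubes $T_k$. The character $\chi_k$ of the restriction of a representation to $\pi_1(B_k)$ is a holomorphic function of the representation. Let $w_k\ge2$ measure the length of the meridian of $T_k$. We state our main estimate loosely here.

\medskip\noindent
{\bf Theorem \ref{growth}.} {\em Passing from $k-1$ to $k$ multiplies the determinant of the Hermitian form $\sum_{j\le k}|d\chi_j|^2$ by at least $w_k^c$, where $c>0$ depends only on the topology of the end.}
\medskip

The determinant is used because the fastest growing direction may change from one block to the next.

\medskip\noindent
{\bf Summary of the proof of Theorem \ref{main}:}
Suppose first that $\rho$ has a degenerate end of bounded geometry. Let $r_k$ be the radius of the ball about $\rho$ on which the first $k$ block characters vary by a fixed small amount. By Theorem \ref{growth}, $r_k$ decays exponentially. Each block character is controlled algebraically by the earlier ones. It follows that, for a definite proportion of $k$, some block character rescaled by $r_k$ is close to a non-constant entire map. By Picard's theorem such a map must leave the discrete locus. So $AH(M)$ has holes near $\rho$ at a definite proportion of scales, which forces the dimension to drop.

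Short geodesics are the main difficulty. Crossing one tube can shrink the radius by a power of $w_k$, and the argument gives no holes at the scales that are skipped. These may be almost all scales. We show that, at a definite proportion of them, $\rho$ is very close to the real hypersurface on which the squared complex length of the core curve is real. The curve depends on $\rho$, but a comparison of hierarchies shows that boundedly many curves occur in any one cube. This is a second mechanism for the dimension to drop.

\medskip\noindent
{\bf Relationship to earlier work:}
Abikoff \cite{Ab} showed that Bers boundary points whose limit sets have area zero are limits of exterior points. McMullen \cite{Mc1} showed that cusps are dense in the Bers boundary. For the punctured torus, Minsky \cite{Mi1} showed that this boundary is a Jordan curve, and Miyachi \cite{Miy} found its shape near a cusp. Local connectivity of $AH(M)$ at quasiconformally rigid points, conjectured in \cite{BBCM}, is proved in \cite{BBCLM}. We have found no upper bound for the dimension of these boundaries in the literature.

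Theorem \ref{growth} is related to the inflexibility theorems of McMullen \cite{Mc2} and Brock--Bromberg \cite{BB}, and uses the $L^2$ estimate that underlies the work of Hodgson--Kerckhoff \cite{HK}. Those theorems measure depth by hyperbolic distance, which can be exponentially smaller than the number of blocks. Equation \eqref{meridian} below is a holomorphic form of Minsky's estimate for the meridian coefficient \cite{Mi1,Mi2}. The choice of scales follows Pliss \cite{Pl}, the rescaling is in the spirit of Zalcman \cite{Za}, and the passage from holes to dimension is that of Koskela--Rohde \cite{KR}.

\subsubsection*{Further questions}
Our constant $\epsilon(d)$ comes from compactness arguments and is not explicit. We do not treat compressible boundary, and it would be interesting to know whether Theorem \ref{main} holds for Schottky space.

\section{Background}

\subsection{Deformation spaces}\label{deformation}
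We use the notation of \cite{BBCM} for pared manifolds. Let $(M,P)$ have incompressible pared boundary, and let $d$ be the complex dimension of the Teichm\"uller space of that boundary. Consider the variety of characters of $\pi_1(M)$ on which $\tr^2=4$ along $\pi_1(P)$. Near $AH(M,P)$ it is a complex manifold of dimension $d$. Its tangent space at $\rho$ consists of the classes in $H^1(\pi_1(M);\mathrm{Ad}\,\rho)$ on which $d\tr p$ vanishes for all $p\in\pi_1(P)$ \cite[Thm.~8.44]{Ka}.

The interior of $AH(M,P)$ consists of the geometrically finite representations whose only parabolics come from $P$ \cite{Mar,Su}, and it is dense \cite{BCM}. Discrete, faithful representations lift to $\mathrm{SL}_2(\C)$ \cite{Cu}, and we work with such lifts. The discrete, faithful characters of a non-abelian free group form a closed set \cite{Jo}.

A countable union of sets of upper Minkowski dimension at most $s$ has packing dimension, and hence Hausdorff dimension, at most $s$.

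\subsection{Hierarchies and model manifolds}
Let $N$ be a hyperbolic 3-manifold with finitely generated fundamental group. Suppose that the complement of its cusps has a degenerate end facing an incompressible surface $R$. The cover $N_R$ has end invariants $\nu^\pm$, and we orient $R$ so that the given end is the top one.

A resolution of the hierarchy of $\nu^\pm$ gives pants decompositions $\Pi_k$ of $R$, indexed by an interval of integers which is unbounded above. At step $k$, a curve $\alpha_k$ of $\Pi_{k-1}$ is replaced by an elementary move in a one-holed torus or four-holed sphere $W_k$. The indices $k$ for which a given curve lies in $\Pi_k$ form an interval which is bounded above. We use the following facts, in which all constants depend only on $R$. In statements about $\alpha_k$ we assume that this curve was introduced at an earlier step.

\begin{enumerate}
\item[(M1)] The model manifold is a union of blocks and tubes in $R\times\mathbb R$. Step $k$ contributes a block $B_k\cong W_k\times[0,1]$, isometric to one of two standard blocks and containing a standard {\em slab} $W_k\times I_k$. Its boundary consists of at most six annuli and of pairs of pants, along which it is glued to other blocks. Its lower pants are the components of $W_k\setminus\alpha_k$.

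\item[(M2)] The tube $T_k$ of $\alpha_k$ is the product of a collar of $\alpha_k$ with an interval. It is isometric to a metric neighborhood of a closed geodesic. Its boundary is a flat torus tiled by annuli of a fixed size, with cores homotopic to $\alpha_k$. One annulus belongs to $B_k$, and the other $h_k\ge1$ belong to earlier blocks. We let $w_k$ be $2$ plus the length of the meridian, so that $h_k\lesssim w_k$.

\item[(M3)] Vertical rays going up from $T_k$, or from the slab of $B_k$, miss the interiors of the blocks $B_j$ with $j<k$.

\item[(M4)] The model is uniformly bilipschitz to the augmented convex core of $N_R$. The blocks of large index lie in a neighborhood $U\cong R\times[0,\infty)$ of the top end which embeds isometrically in $N$.

\item[(M5)] Every sufficiently short simple curve lies in some $\Pi_k$. If $\alpha=\alpha_k$ has complex length $\lambda$ and $\omega=2\pi i/\lambda$, then
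$$|\omega|\asymp w_k,\qquad \Im\omega\asymp h_k,\qquad d_\alpha(\nu^-,\nu^+)\ge cw_k-Ch_k,$$
where $d_\alpha$ is the annular projection distance.

\item[(M6)] Suppose that $\alpha$ is sufficiently short and is crossed by $\gamma\in\Pi_i$. If $\alpha$ appears after index $i$, then $d_\alpha(\gamma,\nu^-)\lesssim1$. If it appears before, then $d_\alpha(\gamma,\nu^+)\lesssim1$.

\item[(M7)] If $\gamma\in\Pi_i$, $\gamma'\in\Pi_j$ and $\gamma''\in\Pi_l$ with $i\le j\le l$, then in the curve complex
$$d_R(\gamma,\gamma'')\ge d_R(\gamma,\gamma')+d_R(\gamma',\gamma'')-6.$$
\end{enumerate}

Properties (M1)--(M3) are in \cite[\S8]{Mi2}, and (M4) is the Bilipschitz Model Theorem (see \cite[\S1.3]{BCM} for the embedding). Property (M5) combines the Length Bound Theorem of \cite{BCM} with \cite[Thm.~9.1]{Mi2}, and (M6) follows from \cite[Thm.~1.3]{BBCM0}. Property (M7) holds because the $\Pi_k$ contain vertices which advance monotonically along the main geodesic.

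\subsection{Twisted forms}
Let $E\to N$ be the flat bundle with fiber $\mathfrak{sl}_2(\C)$ given by the adjoint representation, with its natural Hermitian metric. Wedge products of $E$-valued forms are taken using the flat bilinear form $\tr(XY)$. Our forms are locally square integrable and $d$ is taken in the sense of distributions, so forms may be transported by bilipschitz maps. Unmarked norms are $L^2$ norms.

If a loop $\gamma$ has holonomy $A$, then the traceless part $A^\circ$ is a flat section along $\gamma$. Let $\theta_\gamma$ be $A^\circ$ times a Thom form of $\gamma$. For a closed 1-form $\phi$ we have, up to a sign convention,
$$d\tr\gamma([\phi])=\int\phi\wedge\theta_\gamma .$$

\begin{lemma}\label{solve}
If $\theta$ is a closed, compactly supported $E$-valued 2-form, then there is a 1-form $\eta$ with $d\eta=\theta$ and $\|\eta\|\le C\|\theta\|$, where $C$ is universal. For two such pairs, $\int\eta\wedge\theta'=\int\eta'\wedge\theta$.
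\end{lemma}

\begin{proof}
The formula of Matsushima and Murakami \cite{MM} (see \cite[\S1]{HK}) gives $\|d\phi\|^2+\|d^*\phi\|^2\ge c\|\phi\|^2$ for compactly supported 1-forms. Since $E$ is self-dual, the Hodge star gives the same inequality for 2-forms. As $N$ is complete, the Laplacian $\Delta$ on 2-forms is essentially self-adjoint, and so has a bounded inverse.

Put $\psi=\Delta^{-1}\theta$ and $\eta=d^*\psi$. The form $d^*d\psi=\theta-d\eta$ is closed and coexact, so it vanishes. Also $\|\eta\|^2\le\langle\theta,\psi\rangle\le C\|\theta\|^2$. The last assertion is Stokes' theorem for $\eta\wedge\eta'$, which applies because $N$ is complete and all four forms are in $L^2$.
\end{proof}

\subsection{Families and block characters}
A {\em family} is a holomorphic map $z\mapsto\rho_z$ from the ball of radius $2$ in $\C^d$ to the $\mathrm{SL}_2(\C)$ representations of a finitely generated, torsion-free group $\Gamma$. Let $\DD$ be the set of $z$ for which $\rho_z$ is discrete and faithful. A point $z_0\in\DD$ with $|z_0|<1$ is {\em admissible of type $R$} if
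\begin{itemize}
\item its quotient $N$ has a degenerate end facing an incompressible surface $R$, and
\item every class in $H^1(N;E)$ which has a representative that is square integrable off a neighborhood $U$ as in (M4) is the derivative of the family along some vector at $z_0$.
\end{itemize}
Our results will follow from this statement.

\begin{theorem}\label{technical}
There exists $\epsilon=\epsilon(R,d)>0$ such that, in any family, the admissible points of type $R$ form a set of packing dimension at most $2d-\epsilon$.
\end{theorem}

Until Section \ref{proof}, constants denoted $c,C$ or implied by $\lesssim,\asymp$ depend only on $R$ and $d$. Constants denoted $C_*$ may also depend on the family and on $z_0$.

Fix an admissible point $z_0$, and choose $U$ disjoint from a compact core of $N$. Renumber the steps so that, for some $k_0$, the blocks of index at least $-k_0$ lie in $U$ and no curve of $\Pi_{-k_0}$ survives in $\Pi_0$. For $k\ge1$, the blocks along $\partial T_k$ then have indices in $[-k_0,k]$. For later use choose $k_1>0$ and curves $\gamma_0\in\Pi_0$, $\gamma_1\in\Pi_{k_1}$ with $d_R(\gamma_0,\gamma_1)\ge10$.

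For each standard block, fix a finite list of loops whose traces generate the coordinate ring of its character variety. These traces embed the variety in affine space. At an irreducible character the variety is smooth, and their differentials span the dual of its tangent space $H^1(W;E)$. Let $\chi_j(z)$ be the character of $\rho_z$ on $\pi_1(B_j)$, in these coordinates. By (M4), the points $\chi_j(z_0)$ lie in a compact set $\KK$ of discrete, faithful characters which depends only on $R$.

For a loop $\gamma$ on the list, let $e_\gamma$ be the closed 1-form on $W_j$, with compact support in the interior, which is Poincar\'e dual to $\gamma$ with coefficient $A^\circ$. Let $f$ be a standard function rising from $0$ to $1$ on $I_j$. We may take $\theta_\gamma=df\wedge e_\gamma$, and then $\|\theta_\gamma\|\lesssim1$ by (M4). So for every 1-form $\phi$ which is closed on $B_j$,
\begin{equation}\label{local}
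|d\chi_j([\phi])|\lesssim\|\phi\|_{L^2(W_j\times I_j)} .
\end{equation}

For a holomorphic map $F$ and $r\le1$, write $[F]_r=\sup_{|z-z_0|\le r}|F(z)-F(z_0)|$. The Schwarz lemma gives $[F]_{tr}\le t[F]_r$ for $t\le1$. By the three circles theorem, $\log[F]_r$ is convex in $\log r$. Set
$$G_k(r)=r+\sum_{j=-k_0}^k[\chi_j]_r .$$

\section{Crossing a tube}\label{crossing}

In this section we control the character of $B_k$ in terms of the earlier blocks. Fix $k\ge1$, and write $\alpha,w,h$ for $\alpha_k,w_k,h_k$.

\subsection{The meridian relation}
Let $A$ be the holonomy of $\alpha$, with sign chosen so that $\Re\tr A\ge0$ at $z_0$, and let $X$ be its principal logarithm. Then $X^2=(u/4)I$, where $u=\lambda^2$ is a holomorphic function of $\tr A$. We write $u_k$ or $u_\alpha$ when the curve needs to be named. Since $u=-4\pi^2/\omega^2$, property (M5) gives, at $z_0$,
\begin{equation}\label{size}
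|u|\asymp w^{-2},\qquad|\Im u|\lesssim hw^{-3}.
\end{equation}
For $A\ne I$, the centralizer of $A$ consists of the matrices $\pm\exp(tX)$. We have $\exp(tX)=\pm I$ exactly when $t=0$, or $\lambda\ne0$ and $t\in\omega\mathbb Z$.

If the pair $(A,B)$ is irreducible, then J\o rgensen's matrix $AB-BA$ is invertible. It defines a half-turn $\iota(B)\in\mathrm{PSL}_2(\C)$ which conjugates $A$ to $A^{-1}$. So for two such pairs, $\iota(B')\iota(B)=\exp(\tau X)$ for some $\tau$. Conjugating $B'$ by $\exp(sX)$ adds $2s$ to $\tau$.

Let $D_0=B_k,D_1,\dots,D_h$ be the blocks containing the annuli of $\partial T_k$, in cyclic order. Each block is listed at most six times. Consecutive annuli meet in a boundary circle of a gluing pair of pants. Choose a point on each circle, and join these points by arcs of bounded length which cross $D_1,\dots,D_h,D_0$ in turn. On $\partial T_k$, the resulting loop differs from the meridian by $O(w)$ copies of $\alpha$. Use the arcs to regard the groups $\pi_1(D_j)$ as subgroups of $\pi_1(R)$ containing $\alpha$.

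For $0\le j\le h$, let $g_j$ be a loop of bounded length which, with $\alpha$, generates the pants group between $D_j$ and the next block. Carrying $g_0$ once around the torus gives $g_{h+1}=\alpha^ng_0\alpha^{-n}$ with $|n|\lesssim w$. Then $\alpha,g_{j-1},g_j$ are words of bounded length in $\pi_1(D_j)$ for $1\le j\le h$, and $\alpha,g_h,g_{h+1}$ are words of bounded length in $\pi_1(D_0)$. Define $\tau_0,\dots,\tau_h$ by
$$\iota(g_j)\iota(g_{j-1})=\exp(\tau_jX)\quad(1\le j\le h),\qquad\iota(g_{h+1})\iota(g_h)=\exp(\tau_0X).$$
Only finitely many triples of words occur, and $\KK$ is compact. So there is $\delta_0>0$ such that $\tau_j$ has a bounded holomorphic branch, with bounded derivative, on the $\delta_0$-ball about the character of $D_j$ at $z_0$.

Multiplying the defining equations gives $\exp(\sum\tau_jX)=\exp(2nX)$ in $\mathrm{PSL}_2(\C)$. Hence there is an integer $m$ such that, at $z_0$,
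\begin{equation}\label{meridian}
\sum_{j=0}^h\tau_j=2n+m\omega .
\end{equation}
As $|\omega|\asymp w$, we have $|m|\lesssim1$. By continuity \eqref{meridian} holds for all nearby representations of $\pi_1(R)$. The representation variety of $\pi_1(R)$ is smooth at irreducible points, so every $\xi\in H^1(R;E)$ satisfies
\begin{equation}\label{dmeridian}
\sum_{j=0}^hd\tau_j(\xi)=\frac{m\omega^3}{8\pi^2}\,du(\xi).
\end{equation}

\subsection{The new block}
The groups $\langle\alpha,g_h\rangle$ and $\langle\alpha,g_{h+1}\rangle$ are those of the lower pants of $B_k$ on the two sides of $\alpha$. Complex twisting along $\alpha$ defines a holomorphic flow $\Tw_s$ on characters of $W_k$ which are irreducible on these pants. It conjugates the second group by $\exp(sX)$ relative to the first. So it preserves the characters of the pants and adds $2s$ to $\tau_0$.

By the Mayer--Vietoris sequence, a class in $H^1(W_k;E)$ which vanishes on the lower pants is a multiple of the infinitesimal twist. Thus the pants characters and $\tau_0$ together define an immersion. After reducing $\delta_0$, they are uniformly bilipschitz coordinates on the $\delta_0$-ball about $\chi_k(z_0)$.

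\begin{lemma}\label{step}
For all sufficiently small $\delta>0$, the following hold whenever $G_{k-1}(r)\le\delta$.
\begin{enumerate}
\item $[u]_r\lesssim G_{k-1}(r)$.
\item Suppose that $[u]_r\le|u(z_0)|/2$, and put $s(z)=m(\omega(z)-\omega(z_0))/2$. Then for $|z-z_0|\le r$ we have $\chi_k(z)=\Tw_{s(z)}\chi'(z)$, where $\chi'(z_0)=\chi_k(z_0)$ and $[\chi']_r\lesssim G_{k-1}(r)$.
\item If $w^3[u]_r$ is sufficiently small, then $[\chi_k]_r\lesssim G_{k-1}(r)+w^3[u]_r$.
\item If $G_k(r)\le\delta$ and $m\ne0$, then $[u]_r\lesssim w^{-3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The trace of $\alpha$ and the characters of the lower pants are functions of the characters of $D_1$ and $D_h$. So they vary by $O(G_{k-1}(r))$, which gives (1). Likewise $\sum_{j\ge1}[\tau_j]_r\lesssim G_{k-1}(r)$.

For (2), put $\chi'(z)=\Tw_{-s(z)}\chi_k(z)$. Modulo $\omega(z)\mathbb Z$, its twist parameter is
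$$2n+m\omega(z)-\sum_{j\ge1}\tau_j(z)-2s(z)=2n+m\omega(z_0)-\sum_{j\ge1}\tau_j(z).$$
At $z_0$ this expression equals our branch of $\tau_0$. By continuity it equals $\tau_0(\chi'(z))$ on any ball about $z_0$ which $\chi'$ maps into the $\delta_0$-ball. On such a ball all the coordinates of $\chi'$ vary by $O(G_{k-1}(r))$, and hence so does $\chi'$. If $\delta$ is small, this keeps $\chi'$ in the $\delta_0/2$-ball. The estimate therefore holds out to radius $r$.

Part (3) follows from (2), since \eqref{size} gives $|s|\lesssim w^3[u]_r$.

In (4), all the branches $\tau_j$, including $\tau_0$, are defined on the ball. Put $\tau=\sum\tau_j-2n$. Then $u\tau^2$ takes values in $-4\pi^2\mathbb Z$, so it is the constant $-4\pi^2m^2$. Since $|\tau(z_0)|\asymp w$ and $[\tau]_r\lesssim\delta$, we get $[u]_r\lesssim w^{-3}$.
\end{proof}

We fix such a $\delta<1$ from now on.

\section{Growth of deformations}

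Choose finitely many {\em core loops} $\gamma$ in the compact core so that the functionals $d\tr\gamma$ separate points of $H^1(N;E)$. This is possible because $\rho_{z_0}$ is irreducible. A class $\xi$ which is represented off $U$ by an $L^2$ form $\eta$ is then the derivative along a vector $v$ with
\begin{equation}\label{vector}
|v|\le C_*\max_\gamma|d\tr\gamma(\xi)|\le C_*\|\eta\|.
\end{equation}
Choose $\epsilon_0\in(0,1)$, depending on $z_0$, so that $\epsilon_0|v|^2\le\|\eta\|^2$ always holds here. Define Hermitian forms on $\C^d$ by
$$q_k(v)=\epsilon_0|v|^2+\sum_{j=-k_0}^k|d\chi_j(v)|^2 .$$

\begin{theorem}\label{growth}
There is $c>0$ such that $\det q_k\ge w_k^c\det q_{k-1}$ for all $k\ge1$.
\end{theorem}

We prove this together with a statement about long meridians.

\begin{lemma}\label{long}
There is a constant $w^*$ such that, if $w_k\ge w^*$, then $m\ne0$ in \eqref{meridian}, and the gradient of $u_k$ at $z_0$ has length at least $1/(C_*\sqrt{h_k})$.
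\end{lemma}

\begin{proof}[Proof of Theorem \ref{growth} and Lemma \ref{long}]
Suppose that $\beta$ is a 1-form supported on the upward rays from $T_k$ or from the slab of $B_k$, and that $\theta=d\beta$ has compact support. Take $\eta$ from Lemma \ref{solve}, and put $\xi=[\beta-\eta]$. By (M3), $\xi$ is represented by $-\eta$ off $U$ and on every earlier block. The slabs are disjoint, so \eqref{local} and \eqref{vector} show that $\xi$ is the derivative along a vector $v$ with
\begin{equation}\label{old}
q_{k-1}(v)\lesssim\|\theta\|^2 .
\end{equation}
Since $q_k\ge q_{k-1}$, we also have
$$\frac{\det q_k}{\det q_{k-1}}\ge1+\frac{|d\chi_k(v)|^2}{q_{k-1}(v)} .$$
We make two choices of $\beta$.

\subsubsection*{Step 1: A source in the block}
At a point of $\KK$, the restriction map $H^1(W_k;E)\to H^1(\partial W_k;E)$ is onto, because $H^2_c(W_k;E)=0$. The dimensions are $3$ and $1$, or $6$ and $4$, so its kernel has dimension two. The intersection form on $H^1_c(W_k;E)$ therefore has rank two (compare Goldman \cite{Go}). The classes of the $e_\gamma$ span this space, and their intersection numbers depend continuously on the character. By compactness, there are $\gamma,\gamma'$ on the list with $|\int e_\gamma\wedge e_{\gamma'}|\gtrsim1$.

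Take $\beta=fe_\gamma$, extended upward with $f=1$ and downward by zero. Then $\theta=\theta_\gamma$. Define $\beta',\theta',\eta',\xi'$ from $\gamma'$ in the same way. We have
$$\int\beta\wedge\theta'=-\int\beta'\wedge\theta=\pm\frac12\int_{W_k}e_\gamma\wedge e_{\gamma'},$$
while $\int\eta\wedge\theta'=\int\eta'\wedge\theta$. Subtracting,
$$|d\tr\gamma'(\xi)-d\tr\gamma(\xi')|=\Big|\int e_\gamma\wedge e_{\gamma'}\Big|\gtrsim1 .$$
So $|d\chi_k|\gtrsim1$ on one of $\xi,\xi'$. By \eqref{old}, $\det q_k\ge(1+c)\det q_{k-1}$. This proves the theorem when $w=w_k$ is bounded.

\subsubsection*{Step 2: A source in the tube}
Suppose that $w$ is large. In the model tube, let $y$ be the distance to the core and let $d\psi$ be the angular form. The radius $y_0$ of the tube satisfies $2\pi\sinh y_0=w-2$. The boundary has area $\asymp h\lesssim w$, so the core has length $O(1/w)$, and the region $\{y\le1\}$ has volume $O(1/w)$.

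The curve $\alpha$ has bounded length on $\partial T_k$. So in the universal cover it moves the points of $\{y\le2\}$ by $O(1/w)$, and by (M4) the same is true in $N$. An isometry which moves a ball of definite radius by $O(1/w)$ is within $O(1/w)$ of the identity. Thus $|X|\lesssim1/w$ on $\{y\le1\}$, where we regard $X$ as a flat section over the tube.

Let $f(y)$ rise from $0$ to $1$ on $[1/2,1]$, and put $\theta=X\,df\wedge d\psi/2\pi$. This is $X$ times a Thom form of the core, and
$$\|\theta\|^2\lesssim w^{-3}.$$
The core is isotopic in $T_k$ to a level copy of $\alpha$. So $\theta=d\beta$, where $\beta$ is supported on the upward rays from $T_k$, and above $T_k$ equals $X$ times the pullback of the Poincar\'e dual of $\alpha$. On $B_k$, the form $\beta$ represents the infinitesimal twist, up to sign. By \eqref{local} and the Cauchy--Schwarz inequality,
$$d\tau_0(\xi)=\pm2+O(w^{-3/2}),\qquad\sum_{j\ge1}|d\tau_j(\xi)|\lesssim\sqrt h\,w^{-3/2}\lesssim w^{-1}.$$
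The first estimate gives $|d\chi_k(v)|\gtrsim1$. With \eqref{old}, this gives $\det q_k\gtrsim w^3\det q_{k-1}$ and completes the proof of the theorem. Inserting both estimates in \eqref{dmeridian} shows that $m\ne0$ and that $|du(v)|\asymp w^{-3}$.

\subsubsection*{Step 3: Reciprocity}
It remains to show that $|v|\le C_*\sqrt h\,w^{-3}$. Let $\gamma$ be a core loop, and solve $d\eta_\gamma=\theta_\gamma$ by Lemma \ref{solve}. The form $\eta_\gamma$ is closed on $U$, so it defines a class in $H^1(R;E)$. Then
$$|d\tr\gamma(\xi)|=\Big|\int\eta\wedge\theta_\gamma\Big|=\Big|\int\eta_\gamma\wedge\theta\Big|=\tfrac14|du([\eta_\gamma])| .$$
By \eqref{dmeridian} and \eqref{local}, the right side is $O(\sqrt h\,w^{-3}\|\eta_\gamma\|)$. Now apply \eqref{vector}.
\end{proof}

\section{Holes and flat scales}

\subsection{The radii}
For $k\ge0$, define $r_k$ by $G_k(r_k)=\delta$. This is a non-increasing sequence in $(0,1)$. Logarithms are to base $2$ from now on.

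\begin{lemma}\label{radii}
There are constants $0<a\le1\le b$ with the following properties.
\begin{enumerate}
\item $r_k\ge w_k^{-b}r_{k-1}$.
\item $r_k\le C_*\prod_{j=1}^kw_j^{-2a}$.
\item If $w_k$ and $r_{k-1}/r_k$ are sufficiently large, then $[u_k]_{r_k}\asymp w_k^{-3}$.
\item If $w_k$ is sufficiently large and $r_{k-1}/r_k\ge w_k^{a/2}$, then
\begin{equation}\label{doubling}
[u_k]_{2r}\le2^{13/a}[u_k]_r
\end{equation}
whenever $r_k\le r\le\frac12\sqrt{r_kr_{k-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $tw_k^3$ is small, then the Schwarz lemma and Lemma \ref{step}(1),(3) give $G_k(tr_{k-1})\lesssim w_k^3t\delta$. Since $w_k\ge2$, this proves (1).

For a unit vector $v$, Cauchy's estimate gives $q_k(v)^{1/2}\le G_k(r_k)/r_k$. The largest eigenvalue of $q_k$ is at least $(\det q_k)^{1/d}$, so (2) follows from Theorem \ref{growth}.

The upper bound in (3) is Lemma \ref{step}(4), as $m\ne0$. For the lower bound, $G_{k-1}(r_k)\le\delta r_k/r_{k-1}$ is much smaller than $\delta$. So $[\chi_k]_{r_k}\ge\delta/2$, and Lemma \ref{step}(3) gives $w_k^3[u_k]_{r_k}\gtrsim1$.

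For (4), the convex function $\log[u_k]_r$ of $\log r$ increases by at most $3\log w_k+C$ between $r_k$ and $r_{k-1}$, by (3) and Lemma \ref{step}(1). The upper half of this interval has length at least $(a/4)\log w_k$. So the slope on the lower half is at most $13/a$.
\end{proof}

Call $k\ge1$ a {\em record} if
\begin{equation}\label{record}
r_j/r_k\ge\prod_{j<l\le k}w_l^a\qquad\text{for all }0\le j<k .
\end{equation}
Equivalently, $\Phi_k=\log(r_0/r_k)-a\sum_{l=1}^k\log w_l$ is at least as large as all earlier $\Phi_j$. Put $\ell_k=\log(r_{k-1}/r_k)$. The running maximum of $\Phi$ increases only at records, and at a record $k$ it increases by at most $\ell_k$. By Lemma \ref{radii}(2),
\begin{equation}\label{pliss}
\sum_{\text{records }j\le k}\ell_j\ \ge\ \Phi_k\ \ge\ \tfrac12\log(1/r_k)-C_* .
\end{equation}

\subsection{Holes}

\begin{proposition}\label{holes}
There is $\epsilon_1=\epsilon_1(R,d)>0$ such that, if $k\ge1/\epsilon_1$ is a record, then the ball of radius $r_k/\epsilon_1$ about $z_0$ contains a ball of radius $\epsilon_1r_k$ which is disjoint from $\DD$.
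\end{proposition}

\begin{proof}
If not, there is a sequence of families, admissible points $z_0$ and records $k\to\infty$ such that, in the coordinate $\zeta=(z-z_0)/r_k$, the sets $\DD$ become dense in $\C^d$. Note that $r_k\le2^{-ak}\to0$. We suppress the index of the sequence and pass to subsequences freely.

It suffices to find indices $j$ such that $\chi_j$, as a function of $\zeta$, converges locally uniformly on $\C^d$ to a non-constant map. Indeed, the discrete, faithful characters form a closed set, so every value of the limit is such a character. Some trace coordinate is then a non-constant entire function which omits $(-2,2)$, contradicting Picard's theorem.

We may assume that, for each fixed $i\ge0$, the numbers $w_{k-i}$ are bounded or tend to infinity.

\subsubsection*{Case 1: Some $w_{k-i}$ tends to infinity}
Take the least such $i$, and put $j=k-i$. By Lemma \ref{radii}(1), $r_j/r_k$ is bounded. By \eqref{record}, $r_{j-1}/r_j\ge w_j^{a/2}$ eventually. Lemma \ref{radii}(3),(4) shows that the functions $w_j^3(u_j-u_j(z_0))$ of $\zeta$ are locally bounded on $\C^d$ and have a non-constant limit.

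On each bounded set, $u_j/u_j(z_0)\to1$ by \eqref{size}. Since $1\le|m|\lesssim1$, the function $s$ of Lemma \ref{step}(2) also has a non-constant entire limit $s_\infty$. As $r_{j-1}/r_k\to\infty$, the map $\chi'$ converges to a constant $\chi_\infty\in\KK$. Thus $\chi_j\to\Tw_{s_\infty}\chi_\infty$. This limit is non-constant, because twisting changes $\tau_0$.

\subsubsection*{Case 2: Every $w_{k-i}$ is bounded}
Fix $i$, and let $\Omega$ be the ball $|\zeta|<2^{ai}$. By \eqref{record}, the maps $\chi_j$ with $j\le k-i$ are bounded on $\Omega$. We show by induction that $\chi_j$ is locally bounded on $\Omega$ for $k-i<j\le k$.

Use the notation of Section \ref{crossing} for the tube $T_j$. Since $w_j$ is bounded, we may assume that $h$, $n$ and the triples of words are constant. By induction, we may assume that the characters of $D_1,\dots,D_h$ converge on $\Omega$. Let $Z\subset\Omega$ be the set where one of the limiting pairs $(\alpha,g_l)$ is reducible. It is an analytic set which does not contain $0$.

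Consider parameters converging to a point outside $Z$, and conjugate the representations so that they converge on $\langle\alpha,g_0\rangle$. If $(A,B)$ is irreducible, then $I,A,B,AB$ span the $2\times2$ matrices. So a matrix is a continuous function of the pair and of the traces of its products with these four matrices. It follows that the representations converge on $\pi_1(D_1)$, and hence on $\langle\alpha,g_1\rangle$.

Continuing around the tube, they converge on $\langle\alpha,g_h\rangle$. They also converge on $\langle\alpha,g_{h+1}\rangle$, which equals $\langle\alpha,g_0\rangle$. If $W_j$ is a four-holed sphere, these two groups generate $\pi_1(W_j)$. If $W_j$ is a one-holed torus, the remaining generator conjugates one of them to the other, and is bounded because both limits are irreducible. So $\chi_j$ is locally bounded off $Z$. The maximum principle, applied on discs whose boundaries miss $Z$, shows that it is locally bounded on $\Omega$. This completes the induction.

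Since $i$ was arbitrary, each $\chi_{k-i}$ converges on $\C^d$. Now fix $i$ with $2^{ai}\ge2$. Then $G_{k-i}(r_k)\le\delta/2$, so $\sum_{k-i<j\le k}[\chi_j]_{r_k}\ge\delta/2$. One of these $i$ limits is therefore non-constant.
\end{proof}

\subsection{Flat scales}
Let $\Lambda$ be large. A radius $r$ is {\em $\Lambda$-flat} at $z_0$, with curve $\alpha_k$, if $k>k_1$, the doubling inequality \eqref{doubling} holds at $r$, and
$$w_k\ge\Lambda h_k,\qquad\Lambda h_kr_k\le r\le r_{k-1}/\Lambda .$$
In this situation the Schwarz lemma, Lemmas \ref{step}(1) and \ref{radii}(3), and \eqref{size} give
\begin{equation}\label{flat}
\Lambda h_kw_k^{-3}\lesssim[u_k]_r\lesssim\Lambda^{-1},\qquad|\Im u_k(z_0)|\lesssim\Lambda^{-1}[u_k]_r .
\end{equation}

\begin{proposition}\label{scales}
There is $\mu>0$, and for each large $\Lambda$ there is $\mu'>0$, such that for every integer $L\ge1$ one of the following holds:
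\begin{enumerate}
\item[(i)] at least $\mu'L-C_*$ records $k$ satisfy $r_k\ge2^{-L}$;
\item[(ii)] the radius $2^{-i}$ is $\Lambda$-flat for at least $\mu L-C_*$ integers $i\le L$.
\end{enumerate}
Here $\mu$ depends only on $R$ and $d$, while $\mu'$ and $C_*$ may also depend on $\Lambda$.
\end{proposition}

\begin{proof}
We may assume that $L$ is large. Put $\varrho=2^{-L}$, and let $k$ be the first index with $r_k<\varrho$. By Lemma \ref{radii}(2), $k\lesssim L+C_*$. Each block has at most six annuli, so
\begin{equation}\label{heights}
\sum_{j=1}^kh_j\lesssim L+C_* .
\end{equation}

Suppose first that $r_{k-1}\le\varrho^{1/2}$. By \eqref{pliss}, the records $j<k$ have $\sum\ell_j\ge L/4-C_*$. Fix a large number $\bar w$, and sort these records into three types:
$$\text{(I) }w_j\le\bar w;\qquad\text{(II) }w_j>\bar w,\ h_j\le w_j^{a/8};\qquad\text{(III) }w_j>\bar w,\ h_j>w_j^{a/8}.$$
For type III we have $\ell_j/h_j\le bw_j^{-a/8}\log w_j$, which is small when $\bar w$ is large. By \eqref{heights}, we may arrange that these records contribute at most $L/12+C_*$ to the sum. So one of the other two types contributes at least $L/12-C_*$.

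If type I does, then (i) holds, because each such record has $\ell_j\le b\log\bar w$. Suppose that type II does, and take $\bar w$ large in terms of $\Lambda$. For a record $j>k_1$ of type II, \eqref{record} and Lemma \ref{radii}(4) show that every radius in
$$[\,w_j^{a/4}r_j,\ \tfrac12w_j^{a/2}r_j\,]$$
is $\Lambda$-flat. This interval lies in $(r_j,r_{j-1})$ and contains at least $(a/8)\log w_j\ge(a/8b)\ell_j$ powers of two. So (ii) holds with $\mu=a/96b$.

Now suppose that $r_{k-1}>\varrho^{1/2}$. Lemma \ref{radii}(1) gives $w_k\ge\varrho^{-1/2b}$, whereas $h_k\lesssim L+C_*$. For large $L$, Lemma \ref{long} gives $[u_k]_\varrho\ge\varrho^2$, and Lemma \ref{step}(1) gives $[u_k]_{\varrho^{1/2}}\lesssim1$. By convexity, the slope of $\log[u_k]_r$ is at most $9$ for $\varrho\le r\le\varrho^{3/4}$. So every radius in $[\varrho^{7/8},\frac12\varrho^{3/4}]$ is $\Lambda$-flat, and again (ii) holds.
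\end{proof}

\section{Counting cubes}

In this section we prove Theorem \ref{technical}. Let $F$ be a set of admissible points in one family which share the same oriented surface $R$, the same inclusion $\pi_1(R)\to\Gamma$, the same curves $\gamma_0,\gamma_1$, and a common bound for $C_*$. Countably many such sets cover the admissible points. It is therefore enough to cover $F$ by $O(2^{(2d-\epsilon)L})$ sets of diameter $O(2^{-L})$ for every $L$.

Scale the standard dyadic grid so that the cubes of generation $i$ have diameter $2^{-i}$. A curve $\alpha$ is {\em active} on a cube $Q$ at a point $z\in F\cap Q$ if the diameter of $Q$ is $\Lambda$-flat at $z$ with curve $\alpha$.

\begin{lemma}\label{thin}
Given $\kappa>0$, there is an integer $p$ such that the following holds for all large $\Lambda$. If $\alpha$ is active on $Q$, then the points at which it is active lie in at most $\kappa2^{2dp}$ of the subcubes $p$ generations below $Q$. Moreover, if $w$ is the meridian parameter of $\alpha$ at such a point, then
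\begin{equation}\label{osc}
\Lambda w^{-3}\lesssim\osc_Qu_\alpha\lesssim\Lambda^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha$ be active at $z_0$, let $r$ be the diameter of $Q$, and rescale $Q$ to have diameter one. By \eqref{doubling} and \eqref{flat}, the function $(u_\alpha-\Re u_\alpha(z_0))/[u_\alpha]_r$ lies in a fixed normal family on a neighborhood of $\overline Q$, all of whose limits are non-constant. Hence $\osc_Qu_\alpha\asymp[u_\alpha]_r$, and \eqref{osc} follows from \eqref{flat}.

This comparison holds at every point where $\alpha$ is active. By \eqref{flat}, all such points lie in the set where the normalized function has imaginary part $O(1/\Lambda)$. For a non-constant holomorphic function, the points of $\overline Q$ where it is real form a compact set of measure zero. By normality, the proportion of subcubes in question therefore tends to zero, uniformly, as $p,\Lambda\to\infty$.
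\end{proof}

\begin{lemma}\label{few}
If $\Lambda$ is large, then distinct curves which are active on the same cube are disjoint.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ and $\alpha'$ intersect, and are active on $Q$ at $z$ and $z'$ respectively. Let $w$ and $h$ be the parameters of the tube of $\alpha$ at $z$. By \eqref{size} and \eqref{osc}, $|u_\alpha|\lesssim1/\Lambda$ on $Q$. So $\alpha$ is short at $z'$, and by (M5) it appears in the resolution for $z'$.

At $z$, the curve $\alpha$ lies in a pants decomposition of index at least $k_1$. By (M7),
$$d_R(\gamma_0,\alpha)\ge d_R(\gamma_0,\gamma_1)+d_R(\gamma_1,\alpha)-6 .$$
In particular $\gamma_0$ crosses $\alpha$. If $\alpha$ appeared at $z'$ with an index $i\le0$, we would also have
$$d_R(\alpha,\gamma_1)\ge d_R(\alpha,\gamma_0)+d_R(\gamma_0,\gamma_1)-6 .$$
Adding these inequalities contradicts $d_R(\gamma_0,\gamma_1)\ge10$. So at $z'$ the curve $\alpha$ appears after $\gamma_0$, and is removed at some step $j\ge1$.

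Let $k'$ be the step at which $\alpha'$ is removed at $z'$, and suppose that $j<k'$. The diameter $r$ of $Q$ is at most $r_{k'-1}$, so $G_j(r)\le\delta$ at $z'$. Lemmas \ref{long} and \ref{step}(4), applied at $z'$, give
$$\osc_Qu_\alpha\lesssim|u_\alpha(z')|^{3/2}\lesssim w^{-3}+(\osc_Qu_\alpha)^{3/2}.$$
For large $\Lambda$ this contradicts \eqref{osc}. Since the two curves intersect, we conclude that $\alpha'$ appears before $\alpha$ at $z'$. By symmetry, $\alpha'$ appears after $\alpha$ at $z$.

At $z'$, both $\gamma_0$ and $\alpha'$ precede $\alpha$, so $d_\alpha(\gamma_0,\alpha')\lesssim1$ by (M6). At $z$, one precedes $\alpha$ and the other follows it, so (M5) and (M6) give
$$d_\alpha(\gamma_0,\alpha')\ge cw-Ch-C\ge c\Lambda-2C$$
once $\Lambda$ is large. These two estimates are incompatible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{technical}]
Take $\mu$ from Proposition \ref{scales}, and choose $\kappa\in(0,1)$ with $\kappa^\mu\le1/4$. The number of disjoint curves on $R$ is bounded. By Lemmas \ref{thin} and \ref{few}, we can therefore choose $p$ and $\Lambda$, depending only on $R$ and $d$, with the following property. Each cube $Q$ has a collection of at most $\kappa2^{2dp}$ {\em distinguished} subcubes, $p$ generations down, which contains every point at which some curve is active on $Q$. Fix $L$, and divide $F$ according to the two alternatives of Proposition \ref{scales}.

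\subsubsection*{Points with many flat scales}
Each residue class of generations modulo $p$ defines a tree of cubes with $J=2^{2dp}$ children per vertex. Generation $L$ is at depth $n=L/p+O(1)$ in this tree. For a point satisfying (ii), there is a residue class in which its chain of cubes passes to a distinguished child at least $\mu n-O(1)$ times. There are at most $2^n$ choices for the set of these times. So the number of such chains is
$$O(2^n\kappa^{\mu n}J^n)=O(2^{-n}J^n)=O(2^{(2d-1/p)L}).$$

\subsubsection*{Points with many holes}
There are finitely many dyadic grids such that each ball lies in a cube of comparable diameter from one of them \cite{LN}. Let $z$ satisfy (i). By Proposition \ref{holes}, all but boundedly many of its records give a cube containing $z$, of diameter $\asymp r_k$, which has a descendant disjoint from $\DD$ a fixed number $p'$ of generations down. The radii of distinct records differ by a factor of at least $2^a$, so each cube arises boundedly often.

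Each grid and residue class modulo $p'$ defines a tree with $J=2^{2dp'}$ children per vertex. Call a cube {\em marked} if one of its children is disjoint from $\DD$. In one of these finitely many trees, the cube containing $z$ at depth $n=L/p'+O(1)$ has at least $cn-O(1)$ marked ancestors.

Give each cube the weight $(1-1/J)^{-t}$, where $t$ is its number of marked proper ancestors. The total weight of the cubes which meet $\DD$ grows by a factor of at most $J$ from one depth to the next. So the number of relevant cubes at depth $n$ is $O\big(J^n(1-1/J)^{cn}\big)$.

Both counts are $O(2^{(2d-\epsilon)L})$ for some $\epsilon=\epsilon(R,d)>0$.
\end{proof}

\section{Proof of the main theorems}\label{proof}

Theorem \ref{main} is the case of the following statement in which $P$ consists of tori.

\begin{theorem}\label{pared}
Let $(M,P)$ be a pared 3-manifold with incompressible pared boundary, whose Teichm\"uller space has complex dimension $d\ge1$. Then $\dim_P\partial AH(M,P)\le2d-\epsilon(d)$.
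\end{theorem}

\begin{proof}
Cover $AH(M,P)$ by countably many coordinate balls, each the unit ball of a family. If $\gamma$ is not conjugate into $\pi_1(P)$, then $\tr^2\gamma$ is not identically $4$ on such a ball, by the density of the interior. So the points with additional parabolics lie in countably many complex hypersurfaces, whose union has packing dimension at most $2d-2$.

Every other boundary point is geometrically infinite. By Bonahon \cite{Bo}, it has a degenerate end facing an incompressible surface $R$. The Teichm\"uller space of $R$ has dimension at most $d$, so only finitely many topological types of $R$ occur for a given $d$. By Theorem \ref{technical}, it suffices to show that these points are admissible.

Let $\phi$ be a closed form which is square integrable off $U$, and let $p\in\pi_1(P)$ be nontrivial. At depth $t$ in the cusp of $p$, there is a region of volume at least a constant times $e^{-2t}$ which is foliated by loops representing $p$. These loops have length $O(e^{-t})$, and the traceless part of the holonomy has norm $O(e^{-t})$ along them. Averaging over the loops gives $|d\tr p([\phi])|=O(e^{-t})$. Letting $t\to\infty$, we get $d\tr p([\phi])=0$. So $[\phi]$ is tangent to the family, by Section \ref{deformation}.
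\end{proof}

\begin{proof}[Proof of Theorem \ref{bers}]
Let $S$ be the underlying surface of $Y$. We use the family of holonomies of projective structures on $Y$, parametrized by holomorphic quadratic differentials and scaled so that $\overline{\mathcal B_Y}$ lies in the open unit ball. It is an immersion into the character variety \cite{Hu}. The boundary points with parabolics lie in countably many hypersurfaces. Let $F$ be the set of the remaining boundary points. Each of them has a degenerate top end, and a geometrically finite bottom end with conformal boundary $Y$.

\subsubsection*{Admissibility}
Let $\mathcal E$ be the complement of the $1$-neighborhood of the convex core. It is foliated by surfaces $\Sigma_t$ at distance $t$ from the core, of area $O(e^{2t})$. Let $V\subset H^1(S;E)$ be the space of classes which have square integrable representatives on $\mathcal E$. For two such representatives, $\int_{\Sigma_t}\phi\wedge\phi'$ is independent of $t$ and integrable in $t$, so it vanishes. Thus $V$ is isotropic for the cup product on the $2d$-dimensional space $H^1(S;E)$, and $\dim V\le d$.

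The derivative of the family along a quadratic differential $\varphi$ is represented on $Y$, in projective coordinates $x$, by a constant multiple of
$$\varphi(x)\begin{pmatrix}x&-x^2\\1&-x\end{pmatrix}dx .$$
Pull this form back to $\mathcal E$ along the geodesics normal to the $\Sigma_t$. Both the nilpotent coefficient and $dx$ have norm $O(e^{-t})$, so the pullback is square integrable. The tangent space of the family is therefore contained in $V$, and equals $V$ because it has dimension $d$. So every point of $F$ is admissible, and Theorem \ref{technical} gives the bound on packing dimension.

\subsubsection*{Uniformity}
For the Minkowski bound we must avoid the countable decomposition of $F$. We allow all constants to depend on $Y$. The model of each point of $F$ begins with the same pants decomposition $\Pi_0$ and the same boundary block $B_0\cong S\times[0,1]$, whose geometry depends only on $Y$ \cite[\S8]{Mi2}. Treat $B_0$ as a third standard block, with its character in the compact set $\overline{\mathcal B_Y}$, and take $k_0=k_1=0$. Use one slab of $B_0$ as the compact core, and a higher one, contained in $U$, in \eqref{local}.

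The tubes of the curves of $\Pi_0$ now have $B_0$ among their boundary blocks $D_j$. Properties (M2) and (M5) hold for them with constants depending on $Y$, and the arguments above apply to them unchanged. The constants $C_*$ came only from $k_0$, $k_1$, $r_0$, the core loops and \eqref{vector}. They are now uniform on $F$, since the family is an immersion along a compact set.

Finally, the curves $\gamma_0,\gamma_1$ are not needed in Lemma \ref{few}. Every short curve is removed at a step $j\ge1$, and the common end invariant $\nu^-$ replaces $\gamma_0$ in the last paragraph of that proof. The counting argument thus shows that $F$ itself has upper Minkowski dimension less than $2d$.

\subsubsection*{Density}
It remains to see that $F$ is dense in $\partial\mathcal B_Y$. Otherwise some ball $\Omega$, centered on the boundary, meets the boundary only in points with parabolics. These form a set of dimension at most $2d-2$, which does not separate $\Omega$. So $\Omega\subset\overline{\mathcal B_Y}$. But some element $\gamma$ is parabolic at the center, and $\tr\gamma$ is non-constant, so $\gamma$ is elliptic somewhere in $\Omega$. This is a contradiction.
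\end{proof}

\begin{proof}[Proof of Corollary \ref{skin}]
Let $Y=\lim\sigma_M(\rho_n)$ be a point of the frontier. By Thurston's Compactness Theorem \cite{Th}, we may assume that $\rho_n\to\rho$ in $AH(M)$. The map $\sigma_M$ is holomorphic and finite-to-one \cite{Du}, and hence open. So $\rho$ is not in its domain, which is a component of the interior of $AH(M)$. Hence $\rho\in\partial AH(M)$.

The surface $\sigma_M(\rho_n)$ carries a projective structure with injective developing map and with holonomy $\rho_n|_{\partial M}$. By Nehari's bound, a subsequence of these structures converges to a structure $Z$ on $Y$ with holonomy $\rho|_{\partial M}$.

The holonomy map is a local biholomorphism \cite{Hu}. So the pairs $(\rho,Z)$ with matching holonomy, and with $\rho$ near $AH(M)$, form a second countable complex manifold on which $\rho$ is a local coordinate. The conformal structure underlying $Z$ is a holomorphic function on this manifold. The frontier is therefore contained in countably many Lipschitz images of subsets of $\partial AH(M)$, and Theorem \ref{main} applies.
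\end{proof}

\end{document}
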